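\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\from}{\colon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\cB}{\overline{B}}
\DeclareMathOperator{\opspan}{span}
\DeclareMathOperator{\vol}{vol}

\title[Quasi-isometric embeddings of nilpotent groups]{Quasi-isometric embeddings of nilpotent groups with a given asymptotic cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

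\begin{abstract}
For each Carnot group $H$ we construct a Carnot group, of the same step and derived length, into which every simply connected nilpotent Lie group with asymptotic cone $H$ embeds quasi-isometrically. It follows that nilpotent groups of arbitrarily large derived length embed quasi-isometrically in metabelian nilpotent groups. Thus a quasi-isometric embedding between nilpotent groups does not imply an embedding between their Malcev completions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A map $f$ between metric spaces is a \emph{quasi-isometric embedding} if there is a $C>0$ such that
$$C^{-1}d(x,x')-C\le d(f(x),f(x'))\le C\,d(x,x')+C$$
for all $x,x'$. It is a \emph{quasi-isometry} if its image is also coarsely dense. All our nilpotent Lie groups are connected and simply connected, and they carry left-invariant Riemannian metrics unless we say otherwise. A finitely generated torsion-free nilpotent group is a cocompact lattice in such a group, its \emph{Malcev completion}, and is quasi-isometric to it.

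A long-standing conjecture asserts that quasi-isometric nilpotent Lie groups are isomorphic; see \cite{FM,CorSurvey}. Our subject is the corresponding problem for embeddings:
\begin{quote}
\emph{If a nilpotent Lie group $G$ embeds quasi-isometrically in a nilpotent Lie group $G'$, is $G$ isomorphic to a subgroup of $G'$?}
\end{quote}
A positive answer would imply the conjecture. The answer is positive when both groups are Carnot groups \cite{Pansu89,Pauls}, and to our knowledge the general case has been open. We answer it in the negative, and we determine exactly how small the derived length of the target can be.

\begin{thm}\label{thm:main}
Let $G$ be a nilpotent Lie group and let $\ell\ge 1$. Then $G$ embeds quasi-isometrically in a nilpotent Lie group of derived length at most $\ell$ if and only if its asymptotic cone $G_\infty$ has derived length at most $\ell$.
\end{thm}

Here $G_\infty$ is the Carnot group whose Lie algebra is obtained by grading the Lie algebra of $G$ along its lower central series. Pansu \cite{Pansu83} showed that, with a Carnot--Carath\'eodory metric, it is the limit of $G$ under rescaling. Grading preserves the step, but it can shorten the derived series drastically. This leads to the following counterexamples.

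\begin{cor}\label{cor:main}
For every $\ell\ge 3$ there are finitely generated torsion-free nilpotent groups $\Lambda$ and $\Gamma$ such that $\Lambda$ has derived length $\ell$, $\Gamma$ is metabelian, and $\Lambda$ embeds quasi-isometrically in $\Gamma$. In particular, the Malcev completion of $\Lambda$ is not isomorphic to a subgroup of the Malcev completion of $\Gamma$.
\end{cor}

Quasi-isometries are known to detect more than the cone. They preserve Betti numbers \cite{Shalom}, the real cohomology algebra \cite{Sauer,GK}, and Dehn functions, which can differ for groups with the same cone \cite{LIPT}. There are also two ways to compare $G$ with $G_\infty$. Cornulier \cite{CorSBE} showed that they are bilipschitz equivalent up to an additive error $O(r^e)$, $e<1$, on balls of radius $r$. Delabie, Llosa Isenrich, and Tessera \cite{DLT} constructed integrable measure equivalences between them. Neither construction gives a coarsely Lipschitz map.

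The ``only if'' part of Theorem~\ref{thm:main} is a consequence of Pansu's differentiation theorem; see Section~\ref{sec:only if}. The work lies in the converse. To a Carnot group $H$ and an integer $m\ge 1$ we associate a Carnot group $J_m(H)$, made of polynomial maps $\R^m\to H$ and translations of $\R^m$. It has the same step and derived length as $H$.

\begin{thm}\label{thm:universal}
For every Carnot group $H$ there is an $m$ such that every nilpotent Lie group $G$ with $G_\infty\cong H$ embeds quasi-isometrically in $J_m(H)$.
\end{thm}

The proof starts from the method by which Le Donne and Young \cite{LDY} compare a sub-Riemannian manifold with its tangent cone; see \cite{AL,DFO} for applications to hypersurfaces. They connect points in nested cubes to form a tree, and copy the controls of each branch from one space to the other. Two branches that part at scale $r$ incur an error that is smaller than $r$ by a power. Deleting thin collars from the cubes makes this error harmless, and the result is a bilipschitz map on a Cantor set.

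The same transfer makes sense at large scales, where the error in the $j$th layer is $O(r^{j-1})$. The difficulty is that we may not delete anything. Instead, we let the vertices of the tree depend smoothly on a parameter in $\R^m$, in which $G$ sits by a snowflake embedding of exponent $\theta<1$. The endpoint of a transferred branch then becomes a function $\R^m\to H$, and we record a polynomial approximation of this function. Each derivative in the parameter divides the error at scale $r$ by $r^\theta$. If $\theta$ is close to $1$, the $j$th derivatives of the $j$th layer are summable over all scales, and this makes the resulting map coarsely Lipschitz.

The groups $J_m(H)$ are relatives of the jet-space Carnot groups \cite{Warhurst} and of Leibman's groups of polynomial maps \cite{Leibman}. Jets of functions were used to produce Lipschitz maps in \cite{WY}. Our targets have larger dimension than our sources, and we do not settle the conjecture on quasi-isometries. Corollary~\ref{cor:main} does show that a proof of it, or even of the invariance of derived length, must use coarse surjectivity.

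\subsection{Outline of paper}
Section~\ref{sec:prelim} compares the products of $G$ and $G_\infty$ and fixes the snowflake embedding. In Section~\ref{sec:jets} we define $J_m(H)$ and prove an approximation lemma for maps into $H$. Section~\ref{sec:balls} embeds large balls of $G$ with uniform constants. The two theorems are deduced in Section~\ref{sec:proof}. Section~\ref{sec:examples} contains the groups of Corollary~\ref{cor:main}, and an example showing that $H$ cannot replace $J_m(H)$ in Theorem~\ref{thm:universal}.

\section{Preliminaries: asymptotic cones, barycenters, and snowflakes}\label{sec:prelim}

Let $G$ be a nilpotent Lie group of step $s$, with Lie algebra $\fg$ and lower central series $\fg=\fg^1\supset\fg^2\supset\cdots$. We write $\fg^{(0)}=\fg$ and $\fg^{(i+1)}=[\fg^{(i)},\fg^{(i)}]$. The \emph{derived length} is the least $\ell$ with $\fg^{(\ell)}=0$. It equals the derived length of $G$ and of any lattice in $G$.

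Choose subspaces $V_j$ with $\fg^j=V_j\oplus\fg^{j+1}$. Let $V=V_1\oplus\dots\oplus V_s$ be the underlying vector space of $\fg$, and write $x_j$ for the $V_j$-component of $x$. For $a\in V_i$ and $b\in V_j$, set $[a,b]_\infty=[a,b]_{i+j}$. This bracket makes $V$ a stratified Lie algebra $\fh$, whose group is $H=G_\infty$. The dilations $\delta_r x=\sum_j r^jx_j$ are automorphisms of $H$.

We identify both $G$ and $H$ with $V$ by their exponential maps. \emph{The product of $G$ is written $x*y$, and the product of $H$ is written $xy$.} In both groups the identity is $0$ and $x^{-1}=-x$.

Let $d$ be the distance on $G$ and let $d_H$ be a Carnot--Carath\'eodory distance on $H$. Put $|x|=d_H(0,x)$, and let $\|\cdot\|$ denote Euclidean norms. Then $|\cdot|$ is symmetric and subadditive on $H$, and $|\delta_rx|=r|x|$. Moreover,
\begin{equation}\label{eq:ballbox}
C^{-1}|x|\le \max_j\|x_j\|^{1/j}\le C|x|.
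\end{equation}
Here and below, $C$ is a constant that may change from line to line. It depends only on $G$ and on choices that have been fixed. By a theorem of Guivarc'h \cite{Guivarch} (see also \cite{Breuillard}),
\begin{equation}\label{eq:guivarch}
C^{-1}|x^{-1}*x'|-C\le d(x,x')\le C|x^{-1}*x'|+C.
\end{equation}

For $r\ge 1$, define the rescaled product
$$x*_ry=\delta_{1/r}(\delta_rx*\delta_ry).$$
Its bracket sends $a\in V_i$ and $b\in V_j$ to $\sum_{l\ge i+j}r^{i+j-l}[a,b]_l$. By the Baker--Campbell--Hausdorff formula, $x*_ry$ is therefore a polynomial in $(x,y,r^{-1})$, and setting $r^{-1}=0$ gives $xy$.

A path with two successive increments $p$ and $q$ ends at $p*q$ in $G$ and at $pq$ in $H$. We measure the discrepancy by
$$E(p,q)=(p*q)^{-1}\,p\,q.$$
The next lemma is standard. It plays the role of the comparison of curves with equal controls in \cite{LDY}.

\begin{lemma}\label{lem:transfer}
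There is a polynomial map $\widetilde E\from V\times V\times\R\to V$ such that
\begin{equation}\label{eq:transfer}
\delta_{1/r}E(\delta_rp,\delta_rq)=r^{-1}\widetilde E(p,q,r^{-1})\qquad\text{for all }r\ge 1.
\end{equation}
For each $K$ there is a $C_K$ such that $|E(p,q)|\le C_Kr^{1-\frac1s}$ whenever $r\ge1$ and $|p|,|q|\le Kr$.
\end{lemma}
\begin{proof}
The left side of \eqref{eq:transfer} equals $(p*_rq)^{-1}pq$. This is a polynomial in $(p,q,r^{-1})$ that vanishes at $r^{-1}=0$, so it is divisible by $r^{-1}$. If $|p|,|q|\le Kr$, then \eqref{eq:transfer} bounds $\|\delta_{1/r}E(p,q)\|$ by a constant times $r^{-1}$. Now apply \eqref{eq:ballbox}.
\end{proof}

To interpolate between points of $G$ we use the exponential barycenter, as in \cite{BK}.

\begin{lemma}\label{lem:barycenter}
Let $z^1,\dots,z^N\in V$, and let $t_1,\dots,t_N$ be real numbers with sum $1$. There is a unique $b\in V$ such that
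\begin{equation}\label{eq:barycenter}
\sum_i t_i\,(b^{-1}*z^i)=0.
\end{equation}
For $g\in G$, the barycenter of the points $g*z^i$ is $g*b$. For $r\ge 1$, the point $\delta_{1/r}b$ is a polynomial function, depending only on $G$ and $N$, of the $t_i$, the points $\delta_{1/r}z^i$, and $r^{-1}$.
\end{lemma}
\begin{proof}
Put $\beta=\delta_{1/r}b$ and $\zeta^i=\delta_{1/r}z^i$. Then \eqref{eq:barycenter} is equivalent to $\sum_it_i(\beta^{-1}*_r\zeta^i)=0$. The $V_j$-component of this equation expresses $\beta_j$ as a polynomial in $r^{-1}$, the $t_i$, the $\zeta^i$, and $\beta_1,\dots,\beta_{j-1}$. Induction on $j$ gives existence, uniqueness, and polynomial dependence. Equivariance follows from $(g*b)^{-1}*(g*z^i)=b^{-1}*z^i$.
\end{proof}

For the rest of the paper, let
$$\theta=1-\frac1{2s}.$$
Assouad's theorem \cite{Assouad} states that if $(X,d)$ is a doubling metric space, then $(X,d^\theta)$ has a bilipschitz embedding in $\R^m$, where $m$ depends only on $\theta$ and the doubling constant.

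\begin{lemma}\label{lem:snowflake}
There is an $m\ge1$, depending only on $H$, with the following property. After multiplying $d$ by a constant, there are a maximal $1$-separated set $X\subset G$ containing $0$, a number $A\ge 1$, and a map $\xi\from X\to\R^m$ such that
\begin{equation}\label{eq:snowflake}
A^{-1}d(x,x')^\theta\le\|\xi(x)-\xi(x')\|\le\tfrac12\,d(x,x')^\theta\qquad\text{for all }x,x'\in X.
\end{equation}
\end{lemma}
\begin{proof}
Let $\nu=\sum_jj\dim V_j$. The ratio $\vol B(0,r)/r^\nu$ has a finite positive limit as $r\to\infty$ \cite{Pansu83,Breuillard}. Scale $d$ so that this ratio is within a factor $2$ of its limit for all $r\ge\frac12$. Comparing volumes shows that, for $r\ge 1$, an $r$-separated subset of a ball of radius $2r$ has at most $4\cdot5^\nu$ points. Hence any maximal $1$-separated set is doubling with constant $4\cdot 5^\nu$. Apply Assouad's theorem and multiply the embedding by a constant.
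\end{proof}

We fix this metric $d$ and these $m$, $X$, $A$, and $\xi$.

\section{Groups of polynomial maps}\label{sec:jets}

Let $\cP$ be the set of maps $P\from\R^m\to H$ whose $V_j$-component is a polynomial of degree at most $j-1$, for each $j$. This is a finite-dimensional vector space, and it is closed under the pointwise bracket of $\fh$. It is therefore a nilpotent Lie group under the pointwise product. Translations of $\R^m$ act on $\cP$, and we define
$$J=J_m(H)=\cP\rtimes\R^m,\qquad (P,v)(P',v')=\big(P\,P'(\cdot-v),\,v+v'\big).$$
We will use the formula
\begin{equation}\label{eq:difference}
(P,v)^{-1}(P',v')=\big((P^{-1}P')(\cdot+v),\,v'-v\big).
\end{equation}

\begin{lemma}\label{lem:J}
The group $J$ is a Carnot group with the same step and derived length as $H$. If $\fh$ has a homogeneous basis with rational structure constants, then $J$ has a cocompact lattice. If $d_J$ is a Carnot--Carath\'eodory distance on $J$, then
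\begin{equation}\label{eq:evaluate}
d_H(P(v),P'(v))\le C\,d_J\big((P,v),(P',v')\big).
\end{equation}
\end{lemma}
\begin{proof}
The Lie algebra $\fj$ of $J$ is spanned by $\R^m$ and the monomials $v\mapsto v^\alpha a$ with $a\in V_j$ and $|\alpha|<j$. Give $\R^m$ weight $1$, and give such a monomial weight $j-|\alpha|$. The bracket of an element of $\R^m$ with a polynomial is, up to sign, a directional derivative. Thus weights add under brackets. A monomial of weight $k\ge2$ is a partial derivative of a monomial of weight $k-1$, so the elements of weight $1$ generate $\fj$. The largest weight is $s$. Hence $J$ is a Carnot group of step $s$.

Monomials of weight at least $2$ have $j\ge2$. So $\fj^{(1)}$ consists of maps with values in $\fh^{(1)}$, and by induction $\fj^{(i)}$ consists of maps with values in $\fh^{(i)}$ for every $i\ge1$. Since the constant maps form a copy of $\fh$, the derived lengths agree.

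A rational homogeneous basis of $\fh$ gives a rational monomial basis of $\fj$. Malcev's criterion then provides a lattice.

Finally, the dilations of $J$ are $(P,v)\mapsto(\delta_rP(\cdot/r),rv)$. The function $(P,v)\mapsto|P(0)|$ is continuous and homogeneous of degree one, so it is bounded by a multiple of the distance to the identity. Together with \eqref{eq:difference}, this gives \eqref{eq:evaluate}.
\end{proof}

We now describe Taylor expansion in terms of the product of $H$. Let $\cB$ be the closed unit ball of $\R^m$, and let $\cC=C^s(\cB,V)$ with its usual norm $\|\cdot\|_{\cC}$. Pointwise polynomial operations on $\cC$, including the product of $H$, are Lipschitz on bounded sets. We regard $\cP$ as a subspace of $\cC$, and we let
$$\cT=\{T\in\cC\mid \partial^\alpha T_j(0)=0\text{ whenever }|\alpha|<j\}.$$
Then $\cC=\cP\oplus\cT$ as Banach spaces. By Taylor's theorem,
$$[T]=\max_j\ \max_{j\le|\alpha|\le s}\ \sup_{\cB}\|\partial^\alpha T_j\|$$
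is an equivalent norm on $\cT$. Its advantage is that it does not increase when we zoom in. Indeed, for $0<\lambda\le1$, the map $v\mapsto\delta_{1/\lambda}T(\lambda v)$ lies in $\cT$, and its derivative of order $\alpha$ in the $j$th layer acquires the factor $\lambda^{|\alpha|-j}$. Hence
\begin{equation}\label{eq:zoom}
[\delta_{1/\lambda}T(\lambda\,\cdot)]\le[T].
\end{equation}

\begin{lemma}\label{lem:factor}
Every $F\in\cC$ is uniquely a pointwise product $F=QT$ with $Q\in\cP$ and $T\in\cT$. There is an $L\ge1$ with the following property. Suppose that $T\in\cT$ and $F\in\cC$ satisfy $[T]\le1$ and $\|F\|_{\cC}\le1$, and let $TF=QT'$ be the factorization of $TF$. Then
$$\|Q\|_{\cC}\le L\|F\|_{\cC}\qquad\text{and}\qquad[T']\le[T]+L\|F\|_{\cC}.$$
\end{lemma}
\begin{proof}
The $V_j$-component of $QT$ is $Q_j+T_j+S_j$, where $S_j$ is a polynomial in the components $Q_i,T_i$ with $i<j$. So $Q_j$ must be the Taylor polynomial of degree $j-1$ of $F_j-S_j$ at $0$, and $T_j$ must be the remainder. This determines $Q$ and $T$ inductively. It also shows that $F\mapsto(Q,T)$ is Lipschitz on bounded subsets of $\cC$.

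For the estimate, note that the factorization of $T$ itself is $(0,T)$, and that $\|TF-T\|_{\cC}\le C\|F\|_{\cC}$.
\end{proof}

Fix a center $v_0\in\R^m$. If $F$ is an $H$-valued map defined on $\cB(v_0,\rho)$, write
$$F^\rho(v)=\delta_{1/\rho}F(v_0+\rho v),\qquad v\in\cB.$$
The operation $F\mapsto F^\rho$ respects pointwise products and is a bijection of $\cP$. The following lemma is a noncommutative version of Campanato's iteration \cite{Campanato}.

\begin{lemma}\label{lem:campanato}
Let $\lambda=2^{-\theta}$, let $\rho_0>0$, and put $\rho_k=\lambda^{-k}\rho_0$. Let $\Psi_k\from\cB(v_0,\rho_k)\to H$, $0\le k\le n$, be $C^s$ maps, with $\Psi_n$ constant. Suppose that $\Psi_k=\Psi_{k+1}E_k$ on $\cB(v_0,\rho_k)$ for $k<n$, where
$$\sum_{k<n}\|E_k^{\rho_k}\|_{\cC}\le L^{-1}.$$
Then there is a $P\in\cP$ such that
$$d_H(P(v),\Psi_k(v))\le C\rho_k\qquad\text{for all }0\le k\le n\text{ and }v\in\cB(v_0,\rho_k).$$
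The constant $C$ is independent of $n$, $\rho_0$, and $v_0$.
\end{lemma}
\begin{proof}
Put $\eta_k=\|E_k^{\rho_k}\|_{\cC}$. By downward induction on $k$, we write $\Psi_k=P_kT_k$ with $P_k\in\cP$, $T_k^{\rho_k}\in\cT$, and
\begin{equation}\label{eq:tail}
[T_k^{\rho_k}]\le L\sum_{k\le i<n}\eta_i\le1.
\end{equation}
Start with $P_n=\Psi_n$ and $T_n=0$. Suppose that $P_{k+1}$ and $T_{k+1}$ are given. By \eqref{eq:zoom}, we have $T_{k+1}^{\rho_k}\in\cT$ and $[T_{k+1}^{\rho_k}]\le[T_{k+1}^{\rho_{k+1}}]$. Apply Lemma~\ref{lem:factor} to $T_{k+1}^{\rho_k}E_k^{\rho_k}$. We obtain
$$T_{k+1}E_k=Q_kT_k\quad\text{on }\cB(v_0,\rho_k),$$
where $Q_k\in\cP$, $\|Q_k^{\rho_k}\|_{\cC}\le L\eta_k\le1$, and $T_k$ satisfies \eqref{eq:tail}. Set $P_k=P_{k+1}Q_k$.

Let $P=P_0$, so that $P=P_kQ_{k-1}\cdots Q_0$ for every $k$. Fix $v\in\cB(v_0,\rho_k)$ and $i<k$. The $j$th component of $Q_i^{\rho_i}$ is a polynomial of degree at most $j-1$ with bounded coefficients. On the ball of radius $\rho_k/\rho_i$ it is therefore at most $C(\rho_k/\rho_i)^{j-1}$. By \eqref{eq:ballbox},
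$$|Q_i(v)|\le C\rho_i\,(\rho_k/\rho_i)^{1-\frac1s}=C\rho_k\,\lambda^{\frac{k-i}{s}}.$$
Also $|T_k(v)|\le C\rho_k$, by \eqref{eq:tail}. Thus
$$d_H(P(v),\Psi_k(v))\le|T_k(v)|+\sum_{i<k}|Q_i(v)|\le C\rho_k.\qedhere$$
\end{proof}

\section{Embeddings of large balls}\label{sec:balls}

This section proves the following finite version of Theorem~\ref{thm:universal}.

\begin{prop}\label{prop:balls}
There are $r_0\ge3$ and $C>0$ such that the following holds for every $n\ge 1$. Let $r_n=2^nr_0$ and $X_n=\{x\in X\mid d(0,x)\le r_n\}$. Then there is a map $f_n\from X_n\to J$ such that
\begin{enumerate}[(a)]
\item $d_J(f_n(x),f_n(x'))\le C$ whenever $d(x,x')\le3$;
\item $d_J(f_n(x),f_n(x'))\ge C^{-1}d(x,x')-C$ whenever $d(x,x')\le r_n$.
\end{enumerate}
\end{prop}

We first construct, at each scale, a point of $G$ that moves smoothly with a parameter in $\R^m$. These points replace the vertices of the tree in \cite{LDY}. We then transfer the resulting chains to $H$ and apply Lemma~\ref{lem:campanato}.

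\subsection{Constructing the centers}

For $r\ge1$, let
$$U_r=\bigcup_{x\in X}\cB(\xi(x),r^\theta).$$

\begin{lemma}\label{lem:centers}
For each $r\ge1$ there is a smooth map $y_r$ from a neighborhood of $U_r$ to $G$ such that, for every $x\in X$, the map
$$v\longmapsto\delta_{1/r}\big(x^{-1}*y_r(\xi(x)+r^\theta v)\big)$$
has norm at most $C$ in $\cC$. The constant is independent of $r$ and $x$.
\end{lemma}
\begin{proof}
Let $\rho=r^\theta$ and let $Y$ be a maximal $r$-separated subset of $X$. Fix a smooth function $\chi\from\R^m\to[0,1]$ that equals $1$ on $\cB(0,2)$ and is supported in $B(0,3)$. For $z\in Y$, put $\chi_z(v)=\chi((v-\xi(z))/\rho)$. By \eqref{eq:snowflake}, this family is locally finite.

If $v\in\cB(\xi(x),\rho)$, choose $z\in Y$ with $d(x,z)<r$. Then $\|v-\xi(z)\|\le\frac32\rho$, so $\chi_z(v)=1$. Thus $\sum_z\chi_z\ge1$ on $U_r$, and the weights $t_z=\chi_z/\sum_{z'}\chi_{z'}$ are smooth near $U_r$. Let $y_r(v)$ be the barycenter of the points $z\in Y$ with weights $t_z(v)$. Points of weight zero do not affect \eqref{eq:barycenter}, so $y_r$ is smooth.

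Fix $x\in X$. If the support of $\chi_z$ meets $\cB(\xi(x),\rho)$, then $\|\xi(z)-\xi(x)\|\le4\rho$, so $d(x,z)\le(4A)^{1/\theta}r$. Since $X$ is doubling, the number of such $z$ is bounded. By \eqref{eq:guivarch}, the points $\delta_{1/r}(x^{-1}*z)$ lie in a fixed bounded set. The functions $v\mapsto t_z(\xi(x)+\rho v)$ are uniformly bounded in $C^s(\cB)$. By Lemma~\ref{lem:barycenter}, $x^{-1}*y_r$ is the barycenter of the points $x^{-1}*z$, and its image under $\delta_{1/r}$ is a polynomial in these bounded data and $r^{-1}$.
\end{proof}

\subsection{Constructing $f_n$}

Let $r_0\ge3$, to be chosen below. Put $r_k=2^kr_0$ and $\rho_k=r_k^\theta$, and fix $n$. For $k<n$ write $y_k=y_{r_k}$, and let $y_n$ be the constant map $0$. By \eqref{eq:guivarch}, the conclusion of Lemma~\ref{lem:centers} also holds for $y_n$ at scale $r_n$, provided that $x\in X_n$.

For $v\in U_{r_k}$, the points $y_n(v),y_{n-1}(v),\dots,y_k(v)$ form a chain in $G$, with increments
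$$p_i(v)=y_{i+1}(v)^{-1}*y_i(v).$$
We multiply the same increments in $H$:
$$D_k(v)=p_{n-1}(v)\,p_{n-2}(v)\cdots p_k(v),\qquad D_n=0.$$
Given $x\in X_n$, we append a last step from $y_k(v)$ to $x$. That is, for $v\in\cB(\xi(x),\rho_k)$ we set
\begin{equation}\label{eq:psi}
q_k^x(v)=y_k(v)^{-1}*x,\qquad\Psi_k^x(v)=D_k(v)\,q^x_k(v).
\end{equation}
Note that $D_k$ does not depend on $x$, and that $\Psi_n^x$ is the constant map $x$.

\begin{lemma}\label{lem:errors}
For $x\in X_n$ and $k<n$, we have $\Psi_k^x=\Psi_{k+1}^xE_k$ on $\cB(\xi(x),\rho_k)$, where $E_k=E(p_k,q_k^x)$. With center $v_0=\xi(x)$,
$$\|E_k^{\rho_k}\|_{\cC}\le C\,r_k^{-1/2}.$$
The constant is independent of $r_0$, $n$, $k$, and $x$.
\end{lemma}
\begin{proof}
Since $p_k*q_k^x=q_{k+1}^x$, the definition of $E$ gives $p_kq_k^x=q_{k+1}^xE_k$. Multiplying on the left by $D_{k+1}$ proves the first assertion.

For a map $F$ on $\cB(\xi(x),\rho_k)$, write $\widehat F(v)=\delta_{1/r_k}F(\xi(x)+\rho_kv)$. Lemma~\ref{lem:centers} shows that $\widehat{q_k^x}$ is bounded in $\cC$. So is $\widehat{q_{k+1}^x}$, because $r_{k+1}=2r_k$ and $\rho_k\le\rho_{k+1}$. Hence
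$$\widehat{p_k}=\widehat{q_{k+1}^x}*_{r_k}\big(\widehat{q_k^x}\big)^{-1}$$
is bounded in $\cC$ as well. By \eqref{eq:transfer}, $\|\widehat{E_k}\|_{\cC}\le C/r_k$. Finally, $E_k^{\rho_k}=\delta_{r_k/\rho_k}\widehat{E_k}$ and $r_k/\rho_k=r_k^{1/(2s)}\ge1$. Therefore
$$\|E_k^{\rho_k}\|_{\cC}\le C\,(r_k/\rho_k)^s\,r_k^{-1}=C\,r_k^{-1/2}.\qedhere$$
\end{proof}

We now fix $r_0$ so large that the bounds of Lemma~\ref{lem:errors}, summed over all $k\ge0$, total at most $L^{-1}$. This choice does not depend on $n$. By Lemma~\ref{lem:campanato}, for each $x\in X_n$ there is a $P_x\in\cP$ such that
\begin{equation}\label{eq:approx}
d_H(P_x(v),\Psi_k^x(v))\le C\rho_k\qquad\text{for all }0\le k\le n\text{ and }v\in\cB(\xi(x),\rho_k).
\end{equation}
Define
$$f_n(x)=(P_x,\xi(x))\in J.$$

\begin{proof}[Proof of Proposition~\ref{prop:balls}]
Let $x,x'\in X_n$, and suppose that $d(x,x')\le r_k$ for some $0\le k\le n$. By \eqref{eq:snowflake}, the ball $\cB(\xi(x),\rho_k/2)$ is contained in $\cB(\xi(x'),\rho_k)$. Let $v$ be a point of the smaller ball, and put
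$$q=q_k^x(v),\qquad g=x^{-1}*x'.$$
Then $q_k^{x'}(v)=q*g$. The common factor $D_k(v)$ in \eqref{eq:psi} cancels, so
$$\Psi_k^x(v)^{-1}\Psi_k^{x'}(v)=q^{-1}(q*g)=g\,E(q,g)^{-1}.$$
We have $|q|\le Cr_k$ by Lemma~\ref{lem:centers}, and $|g|\le Cr_k$ by \eqref{eq:guivarch}. Lemma~\ref{lem:transfer} then gives $|E(q,g)|\le Cr_k^{1-1/s}\le C\rho_k$. Combining this with \eqref{eq:approx} for both $x$ and $x'$, we find that
\begin{equation}\label{eq:key}
\Big|\,d_H(P_x(v),P_{x'}(v))-|x^{-1}*x'|\,\Big|\le C\rho_k\qquad\text{for all }v\in\cB(\xi(x),\rho_k/2).
\end{equation}

Suppose first that $d(x,x')\le3$, and take $k=0$. By \eqref{eq:key}, the map $(P_x^{-1}P_{x'})(\cdot+\xi(x))\in\cP$ is uniformly bounded on the fixed ball $\cB(0,\rho_0/2)$. Since $\cP$ is finite-dimensional, this map lies in a fixed compact subset of $\cP$. Also $\|\xi(x')-\xi(x)\|\le\rho_0$. By \eqref{eq:difference}, $f_n(x)^{-1}f_n(x')$ lies in a fixed compact subset of $J$. This proves (a).

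For (b), we may assume that $d(x,x')>r_0$, after increasing $C$. Choose $1\le k\le n$ with $r_{k-1}<d(x,x')\le r_k$. Take $v=\xi(x)$ in \eqref{eq:key}, and use \eqref{eq:evaluate} and \eqref{eq:guivarch}. This yields
$$d_J(f_n(x),f_n(x'))\ge C^{-1}d(x,x')-C\,d(x,x')^\theta-C.$$
As $\theta<1$, this implies (b).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We treat the two implications separately.

\subsection{$G_\infty$ has derived length at most $\ell$ $\Rightarrow$ $G$ embeds}\label{sec:if}

By Lemma~\ref{lem:J}, the group $J_m(G_\infty)$ has the same derived length as $G_\infty$. So it is enough to prove Theorem~\ref{thm:universal}.

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $m$ be as in Lemma~\ref{lem:snowflake}; it depends only on $H$. Let $f_n$ be the maps of Proposition~\ref{prop:balls}. After left translations, we may assume that $f_n(0)$ is the identity of $J$.

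Every point of $G$ is within distance $1$ of $X$, and $G$ is geodesic. Hence any $x,x'\in X$ are joined by a chain in $X$ with at most $d(x,x')+1$ steps, each of length at most $3$. This chain lies in $X_n$ for all large $n$. For such $n$, Proposition~\ref{prop:balls} gives
$$C^{-1}d(x,x')-C\le d_J(f_n(x),f_n(x'))\le C\,d(x,x')+C.$$
In particular, the sequence $f_n(x)$ is bounded for each $x\in X$. Since $X$ is countable and $J$ is proper, a subsequence converges pointwise to a map $f\from X\to J$ satisfying the same inequalities.

The inclusion $X\subset G$ is a quasi-isometry, and $d_J$ is quasi-isometric to any left-invariant Riemannian distance on $J$. Thus $G$ embeds quasi-isometrically in $J$.
\end{proof}

\subsection{$G$ embeds $\Rightarrow$ $G_\infty$ has derived length at most $\ell$}\label{sec:only if}

This implication is well known; compare \cite{Pauls}. Suppose that $G$ embeds quasi-isometrically in a nilpotent Lie group $G'$ of derived length at most $\ell$. Passing to asymptotic cones gives a bilipschitz embedding $G_\infty\to G'_\infty$ for Carnot--Carath\'eodory metrics \cite{Pansu83,Breuillard}. By \cite{Pansu89}, a Lipschitz map between Carnot groups is differentiable almost everywhere, and its differential is a homomorphism commuting with dilations. The differential of a bilipschitz map is injective. So $G_\infty$ is isomorphic to a subgroup of $G'_\infty$.

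Having derived length at most $\ell$ is a multilinear identity in $2^\ell$ variables. Evaluated on homogeneous elements, the graded version of a multilinear bracket expression is a component of the original expression. Hence the identity passes from the Lie algebra of $G'$ to that of $G'_\infty$, and then to that of $G_\infty$. \qed

\begin{remark}
The same argument applies to any family of multilinear identities imposed on the commutator subalgebra, because $\fj^{(1)}$ consists of maps with values in $\fh^{(1)}$. For instance, $G$ embeds quasi-isometrically in a nilpotent Lie group whose commutator subgroup has step at most $k$ if and only if $[G_\infty,G_\infty]$ has step at most $k$.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Groups of large derived length with a metabelian cone}\label{sec:witt}

For $n\ge3$, let $\fw_n$ be the Lie algebra with basis $e_1,\dots,e_n$ and brackets
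$$[e_i,e_j]=(j-i)\,e_{i+j},$$
where $e_k=0$ for $k>n$. Its group $W_n$ is the group of $(n+1)$-jets at $0$ of diffeomorphisms of the line that are tangent to the identity.

\begin{prop}\label{prop:witt}
The group $W_n$ has derived length $\lfloor\log_2(n+1)\rfloor$, and its asymptotic cone is metabelian.
\end{prop}
\begin{proof}
The derived algebra of $\opspan\{e_i\mid i\ge a\}$ is $\opspan\{e_i\mid i\ge2a+1\}$. Hence
$$\fw_n^{(k)}=\opspan\{e_i\mid i\ge2^{k+1}-1\},$$
which gives the derived length.

For $j\ge2$, the $j$th term of the lower central series is $\opspan\{e_i\mid i\ge j+1\}$. So we may take $V_1=\opspan\{e_1,e_2\}$ and $V_j=\R e_{j+1}$ for $j\ge2$. If $2\le i<j$, then $e_i$ and $e_j$ have weights adding up to $i+j-2$, while $e_{i+j}$ has weight $i+j-1$. Therefore $[e_i,e_j]_\infty=0$. In the graded algebra, $e_2,\dots,e_n$ thus span an abelian ideal of codimension one.
\end{proof}

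\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $n=2^\ell-1$ and let $H=(W_n)_\infty$. Both $\fw_n$ and $\fh$ have integer structure constants in the basis $e_1,\dots,e_n$. So $W_n$ has a cocompact lattice $\Lambda$, which has derived length $\ell$ by Proposition~\ref{prop:witt}. Let $m$ be given by Theorem~\ref{thm:universal}. By Lemma~\ref{lem:J}, the group $J_m(H)$ is metabelian and has a cocompact lattice $\Gamma$. The quasi-isometric embedding $W_n\to J_m(H)$ gives one from $\Lambda$ to $\Gamma$. Since $\ell\ge3$, the group $W_n$ is not isomorphic to a subgroup of a metabelian group.
\end{proof}

\subsection{A group that does not embed in its own cone}

The smallest group in the previous proof is $W_7$. It shows that the auxiliary variables in Theorem~\ref{thm:universal} are needed.

\begin{prop}
The group $W_7$ does not embed quasi-isometrically in $(W_7)_\infty$.
\end{prop}
\begin{proof}A quasi-isometric embedding between nilpotent Lie groups of the same dimension is coarsely onto, by coarse invariance of domain \cite{KK}. Both groups have lattices. So by Shalom's theorem \cite{Shalom} and Nomizu's theorem, such an embedding would force $\fw_7$ and its graded algebra $\fh$ to have the same Betti numbers.

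Rescale the basis of $\fh$ so that $[e_1,e_i]_\infty=e_{i+1}$ for $2\le i\le6$, and let $(e^i)$ be the dual basis. The exact $2$-forms are spanned by the $e^1\wedge e^i$ with $2\le i\le6$. The forms
$$e^1\wedge e^7,\qquad e^2\wedge e^3,\qquad e^2\wedge e^5-e^3\wedge e^4,\qquad e^2\wedge e^7-e^3\wedge e^6+e^4\wedge e^5$$
are closed and independent modulo exact forms. Thus $b_2(\fh)\ge4$.

On the other hand, $\fw_7=\fw/I$, where $\fw$ has basis $(e_i)_{i\ge1}$ with the same brackets and $I=\opspan\{e_i\mid i\ge8\}$. Goncharova's theorem gives $\dim H_2(\fw)=2$; see \cite{Fuks}. The space $I/[\fw,I]$ is spanned by $e_8$. The exact sequence
$$H_2(\fw)\to H_2(\fw_7)\to I/[\fw,I]$$
therefore shows that $b_2(\fw_7)\le3$.
\end{proof}

\end{document}
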